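\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\renewcommand{\k}{{\bf k}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Classification of the quantizations of a $p$-adic Lie group}
\author{Claude}
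\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the dual unitary $2$-cocycles (non-formal Drinfeld twists) of an arbitrary $p$-adic Lie group. Their classes correspond to the conjugacy classes of closed subgroups endowed with a $2$-cohomology class whose twisted group von Neumann algebra is a type I factor. In a linear group, these subgroups are built from finite ones by finitely many extensions of symplectic type. In particular, $\SL_2(\Q_p)$ has no non-trivial twist. The proof shows that every integrable ergodic action of a $p$-adic Lie group is induced from a square integrable projective representation. This fails in positive characteristic, but by another method we determine all the twists of the affine group of every non-Archimedean local field.
\end{abstract}

\maketitle

{\Small{\bf Keywords:} Equivariant quantization, Local fields, $p$-adic Lie groups, Dual $2$-cocycles, Galois objects, Ergodic actions, Groups of central type}

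\tableofcontents

\section{Introduction}

Rieffel's deformation of $C^*$-algebras \cite{Ri} is attached to the group $\R^d$. Analogues have been sought for K\"ahlerian Lie groups \cite{BG}, for vector spaces over local fields \cite{GJ1} and for many subgroups of affine groups \cite{BGNT1,BGNT2,BGNT3,GM}. Our starting point is \cite{GJ2}, where Gayral and Jondreville build a Fuchs calculus over a non-Archimedean local field $\k$. It is covariant under the subgroup $G_n=U_n\ltimes\k$ of the affine group $\Aff(\k)=\k^\times\ltimes\k$, where $U_n$ is the $n$-th group of principal units. Its phase space is a unimodular quotient $X_n$ of $G_n$, and Jondreville \cite{Jo} proved that the composition of symbols defines a unitary twist of $X_n$. These works produce examples. The question behind them is which groups can be quantized, and in how many ways. We answer it for all $p$-adic Lie groups and for the affine group of any non-Archimedean local field.

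Let us formulate the problem for a general locally compact group $G$. The object which deforms all the actions of $G$ \cite{NT2}, and which turns $G$ into a locally compact quantum group \cite{DC}, is a \emph{dual unitary $2$-cocycle} (a dual cocycle, for short). This is a unitary $\Omega\in W^*(G)\bar\otimes W^*(G)$ such that
$$
(\Omega\otimes1)(\hat\Delta\otimes\iota)(\Omega)=(1\otimes\Omega)(\iota\otimes\hat\Delta)(\Omega),\qquad\mbox{where}\quad\hat\Delta(\lambda_g)=\lambda_g\otimes\lambda_g.
$$
For a unitary $u\in W^*(G)$, the dual cocycles $\Omega$ and $(u\otimes u)\Omega\hat\Delta(u)^*$ are called cohomologous. The problem is to compute the set $H^2(\hat G;\T)$ of cohomology classes.

Equivariant quantization gives a mechanism for producing such classes \cite{BGNT1}. Take a closed subgroup $H\subset G$ and $\omega\in H^2(H;\T)$. Assume that $(H,\omega)$ is of \emph{central type}, which means that the twisted group von Neumann algebra $W^*(H;\omega)$ is a type I factor, and let $(\pi,\CH)$ be its irreducible representation. Assume also that there is a unitary map onto the Hilbert-Schmidt operators
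\begin{equation}\label{Op}
\Op:L^2(H)\to\mathcal L^2(\CH)\qquad\mbox{with}\qquad\pi(h)\Op(f)\pi(h)^*=\Op(\lambda_hf).
\end{equation}
Then one obtains a dual cocycle on $H$, hence on $G$. For a finite group, all classes arise in this way \cite{Was,Mo,EG,Da}; see \cite{BGNT4} for recent developments. For infinite groups this is false, as the irrational rotation algebras show for $G=\T^2$. The set $H^2(\hat G;\T)$ is known for Abelian groups and for some compact groups (see \cite{NT1}, and \cite{Ge} for the algebraic version of the problem). For general $G$, the closest result is \cite[Theorem 2.4]{BGNT1}, which describes the classes whose deformed function algebra is assumed to be a type I factor.

Our main result, Theorem \ref{main}, says that in the $p$-adic world the mechanism always works and misses nothing: \emph{for every $p$-adic Lie group $G$, there is a canonical bijection}
$$
H^2(\hat G;\T)\;\simeq\;\big\{(H,\omega)\mbox{ of central type},\ H\subset G\mbox{ closed}\big\}\big/\mbox{conjugacy}.
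$$
It is deduced from a classification of all the noncommutative homogeneous spaces of $G$ with integrable action (Theorem \ref{erg}): \emph{every integrable ergodic action of $G$ on a von Neumann algebra is induced from a square integrable projective representation of a closed subgroup}. In particular, no compact $p$-adic Lie group acts ergodically on a II$_1$ factor. This settles the $p$-adic counterpart of a question on compact Lie groups which goes back to \cite{HLS}.

We also describe the pairs $(H,\omega)$. If $H$ is linear, then $(H,\omega)$ is of central type exactly when finitely many reductions bring it to a finite group of central type (Theorem \ref{red}). This is a unitary analogue of the reduction of symplectic Lie groups \cite{MR}. It follows that a dual cocycle on a reductive group comes from a finite or from a proper parabolic subgroup, and that $\SL_2(\Q_p)$ cannot be twisted at all.

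In positive characteristic, algebras of type II do occur and we have no general classification. We can nevertheless treat the affine group (Theorem \ref{aff}): \emph{for every non-Archimedean local field $\k$,}
$$
H^2\big(\widehat{\Aff(\k)};\T\big)\;\simeq\;H^2(\hat\k;\T)/\k^\times\;\sqcup\;\bigsqcup_{F}H^2(F^\times;\T),
$$
\emph{where $F$ runs over the closed non-discrete subfields of $\k$.} The first term consists of the twists of the translation group. The others are the twists of $\Aff(F)$ constructed by Gayral and Marie \cite{GM}. What is new is that the list is complete.

Our methods rely on the Frattini subgroup of a pro-$p$ group, on Willis' scale function and on Mackey's normal subgroup analysis. Section \ref{prel} collects the background. Ergodic actions are classified in Section \ref{EA} and dual cocycles in Section \ref{MT}. The affine group is the subject of Section \ref{AG}.

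\section{Preliminaries}\label{prel}

Groups are locally compact and second countable, Hilbert spaces and preduals are separable, and actions and representations are continuous. Haar measures are left invariant, $\Delta$ is the modular function and $\lambda,\rho$ are the regular representations.

A $p$-adic Lie group is an analytic group over $\Q_p$; this includes analytic groups over finite extensions of $\Q_p$. We take the following facts from \cite{DDMS}. Closed subgroups and quotients of $p$-adic Lie groups are $p$-adic Lie groups. Such a group has an open pro-$p$ subgroup, and its compact subgroups are (topologically) finitely generated. The Frattini subgroup $\Phi(K)$ of a pro-$p$ group $K$ is the intersection of the kernels of the continuous homomorphisms $K\to\Z/p\Z$. It is open if and only if $K$ is finitely generated, and no proper closed subgroup of $K$ maps onto $K/\Phi(K)$.

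\subsection{Dual cocycles and their Galois objects}

An action $\alpha$ of $G$ on a von Neumann algebra $N$ is \emph{ergodic} if $N^G=\C$. The formula $\int_G\alpha_g(a)\,dg=\varphi(a)1$ then defines a faithful normal weight. The action is \emph{integrable} if $\varphi$ is semifinite or, equivalently by ergodicity, if $\varphi(a)<\infty$ for one non-zero $a\geq0$. An integrable ergodic action is a \emph{Galois object} if $N\rtimes G$ is a factor. This factor is then of type I, and the definition agrees with De Commer's \cite{DC}, see \cite[Proposition 2.1]{BGNT1}.

Let $\hat W\in W^*(G)\bar\otimes L^\infty(G)$ be the function $g\mapsto\lambda_g^{-1}$. For a dual cocycle $\Omega$, let $N_\Omega\subset\CB(L^2(G))$ be the von Neumann algebra generated by the slices $(f\otimes\iota)(\hat W\Omega^*)$, $f\in W^*(G)_*$, with the action $\Ad\rho$. We will use four known results.
\begin{enumerate}
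\item[(A)] $N_\Omega$ is a Galois object, and $N_\Omega\simeq N_{\Omega'}$ equivariantly if and only if $\Omega$ and $\Omega'$ are cohomologous \cite{DC}, \cite[Proposition 2.7]{BGNT1}.
\item[(B)] The Galois objects of a group $H$ which are type I factors correspond bijectively, up to isomorphism, to the classes $\omega$ such that $(H,\omega)$ is of central type. The object attached to $\omega$ is $(\CB(\CH),\Ad\pi)$ \cite[Theorem 2.4]{BGNT1}.
\item[(C)] If a map \eqref{Op} exists, that is if $\pi\otimes\bar\pi\simeq\lambda$, then this object is of the form $N_\Omega$ \cite[Proposition 2.9]{BGNT1}.
\item[(D)] If $V$ is Abelian, its dual cocycles are the Borel $2$-cocycles of the Pontryagin dual $\hat V$. Every faithful integrable ergodic action of $V$, hence every Galois object, comes from such a cocycle \cite{DS}.
\end{enumerate}

\subsection{Induced actions}

For an action $\beta$ of a closed subgroup $H\subset G$ on $M$, the group $G$ acts by left translations on
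$$
\Ind_H^GM:=\big\{f\in L^\infty(G)\bar\otimes M\;:\;f(gh)=\beta_h^{-1}(f(g)),\ h\in H\big\}\simeq L^\infty(G/H)\bar\otimes M.
$$
We recall the following from \cite[Section X.4]{Ta}. The fixed point algebra of $\Ind_H^GM$ is $M^H$ and its crossed product by $G$ is $(M\rtimes H)\bar\otimes\CB(L^2(G/H))$. An action whose center contains an equivariant unital copy of $L^\infty(G/H)$ is induced from an action of $H$, which is determined by this copy. In particular, for factors $M$ and $M'$, we have $\Ind_H^GM\simeq\Ind_{H'}^GM'$ if and only if the pairs $(H,M)$ and $(H',M')$ are conjugate under $G$.

\begin{lem}\label{ind}
(i) $\Ind_H^GM$ is integrable and ergodic (respectively, a Galois object) if and only if $M$ is.

(ii) Let $\Omega$ be a dual cocycle on $H$ and let $\Omega^G$ be its image in $W^*(G)\bar\otimes W^*(G)$. Then $N_{\Omega^G}\simeq\Ind_H^GN_\Omega$.
\end{lem}

\begin{proof}
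(i) Only integrability needs a comment. With a Borel section $y\mapsto g_y$ of $G/H$, the right Haar measure of $G$ is the product of a $\sigma$-finite measure $\nu$ on $G/H$ by the right Haar measure of $H$. Hence the weights are related by $\varphi(f)=\int\varphi_M(f(g_y))\,d\nu(y)$, and the claim follows.

(ii) The map $\xi\mapsto[x\mapsto(\rho_x^{-1}\xi)|_H]$ identifies $\rho$ with the representation induced from the right regular representation of $H$. On this space, $N:=\Ind_H^GN_\Omega$ acts by decomposable operators. The unitary $Y:=\hat W_G(\Omega^G)^*$ becomes the field $x\mapsto(\lambda_x\otimes1)\hat W_H\Omega^*$. Thus $N_{\Omega^G}\subset N$ and, with $\alpha=\Ad\rho$, we have $(\iota\otimes\alpha_g)(Y)=(\lambda_g^{-1}\otimes1)Y$.

For $a\in N$, let $\tilde a\in L^\infty(G)\bar\otimes N$ be the function $g\mapsto\alpha_g(a)$. Since $(\iota\otimes\alpha_g)(\tilde a)=(\lambda_g^{-1}\otimes1)\tilde a(\lambda_g\otimes1)$, the element $Y^*\tilde aY$ is fixed by $\iota\otimes\alpha$. By ergodicity it lies in $\CB(L^2(G))\otimes1$. Therefore $\tilde a\in\CB(L^2(G))\bar\otimes N_{\Omega^G}$ and $a\in N_{\Omega^G}$.
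\end{proof}

\subsection{The representation theory of groups of central type}\label{RT}

Let $H$ be totally disconnected and let $1\to\T\to\tilde H\to H\to1$ be the central extension of class $\omega$. We write $\tilde L$ for the preimage of a subgroup $L\subset H$. An $\omega$-representation is a unitary representation of $\tilde H$ in which $z\in\T$ acts as the scalar $z$. The regular one is $\lambda^\omega:=\Ind_\T^{\tilde H}({\rm id})$.

Assume that $(H,\omega)$ is of central type, so that $\lambda^\omega$ is a multiple of an irreducible representation $(\pi,\CH)$. For any $\omega$-representation $\varrho\neq0$, Fell's absorption principle says that $\lambda^\omega\otimes\bar\varrho$ is a multiple of $\lambda$. Hence
\begin{equation}\label{fell}
\pi\otimes\bar\varrho\quad\mbox{is quasi-equivalent to}\quad\lambda.
\end{equation}
By \cite{DM} applied to $\tilde H$, there is a positive non-singular operator $D$ on $\CH$ with $\pi(g)D\pi(g)^*=\Delta(g)D$ and
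\begin{equation}\label{orth}
\int_H|\langle\pi(g)\xi,\eta\rangle|^2\,dg=\|D^{1/2}\xi\|^2\,\|\eta\|^2,\qquad\xi\in{\rm Dom}(D^{1/2}),\ \eta\in\CH.
\end{equation}
If $H$ is unimodular, then $D=d^{-1}$ is a scalar. Since the coefficients of $\pi$ are total in $L^2(H)$, we then have the Plancherel formula $\|f\|_2^2=d\,\|\pi(f)\|_2^2$.

We call \emph{lifted subgroup} a compact subgroup $K\subset\tilde H$ which maps isomorphically onto an open subgroup of $H$. Lifted subgroups exist. Indeed, a compact open subgroup of $H$ has a finite dimensional $\omega$-representation, and the kernel of the latter is a lifted subgroup because a continuous homomorphism from a profinite group to $PU(n)$ has open kernel.

Let $P_K$ be the projection onto the space $\CH^K$ of $K$-fixed vectors. It is non-zero, since $\lambda^\omega$ has $K$-fixed vectors, and it commutes with $D$. Choose an orthonormal basis $(e_i)$ of $\CH^K$ in the domain of $D^{-1/2}$. By the polarized form of \eqref{orth}, the functions $\langle\pi(g)D^{-1/2}e_i,e_j\rangle$ are orthonormal, and they are constant on $K$. Bessel's inequality for the characteristic function of $K$ gives
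\begin{equation}\label{HS}
\Tr(D^{-1}P_K)\leq\Vol(K)^{-1}.
\end{equation}

\section{The ergodic actions of a $p$-adic Lie group}\label{EA}

\subsection{The compact case}

We start with an observation valid for any totally disconnected group.

\begin{lem}\label{min}
Let $G$ act integrably and ergodically on $N$, and let $K\subset G$ be a compact open subgroup. Then $N^K$ has a minimal projection. If $G$ is compact, then $N^K$ is finite dimensional.
\end{lem}

\begin{proof}
For $a\geq0$ in $N^K$ we have $\varphi(a)1\geq\int_K\alpha_g(a)\,dg=\Vol(K)\,a$. Hence each non-zero projection of $N^K$ has weight at least $\Vol(K)$. Average over $K$ a non-zero positive element of finite weight, and take a spectral projection. This gives a non-zero projection $q\in N^K$ with $\varphi(q)<\infty$. An orthogonal family of non-zero projections of $qN^Kq$ has at most $\varphi(q)/\Vol(K)$ members, so $qN^Kq$ is finite dimensional. If $G$ is compact, we may take $q=1$.
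\end{proof}

The next lemma is a variant of the classical fact that the irreducible representations of a finite $p$-group are monomial.

\begin{lem}\label{frat}
If a pro-$p$ group $K$ acts ergodically on $B\neq\C$, then $B^{\Phi(K)}\neq\C$.
\end{lem}

\begin{proof}
The algebras $B^L$, for $L$ open and normal in $K$, have dense union. Choose such an $L$, maximal with the property that $A:=B^L\neq\C$. The finite $p$-group $K/L$ is non-trivial, so it has a normal subgroup $L'/L$ of order $p$. By maximality, $L'/L$ acts ergodically on $A$. Every eigenvector of this action is then a multiple of a unitary, and the eigenspaces have dimension at most one. Hence $A$ is spanned by the powers of one unitary eigenvector and $A\simeq\C^p$. The group $K$ acts on $A$ through a $p$-subgroup of the symmetric group $S_p$, which has order at most $p$. Thus $A\subset B^{\Phi(K)}$.
\end{proof}

\begin{prop}\label{cpt}
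A factor on which a finitely generated pro-$p$ group acts ergodically is finite dimensional.
\end{prop}

\begin{proof}
Let $K$ act ergodically on the factor $M$. Take a decreasing basis $(K_m)$ of open normal subgroups and set $M_m:=M^{K_m}$. Since $\Phi:=\Phi(K)$ is open, the algebras $M^\Phi$ and $M_m$ are finite dimensional by Lemma \ref{min}. The algebras $M_m'\cap M^\Phi$ decrease and their intersection is central in $M$. Hence $M_m'\cap M^\Phi=\C$ for some $m$.

The algebra $B:=M_m'\cap M$ is $K$-invariant and $B^\Phi=\C$, so $B=\C$ by Lemma \ref{frat}. In particular $M_m$ is a full matrix algebra, and $M\simeq M_m\otimes B=M_m$.
\end{proof}

\subsection{The general case}

We use Mackey's point realization theorem \cite{Ma2}: an action on a commutative von Neumann algebra comes from an essentially unique standard Borel $G$-space with a quasi-invariant measure. It has the following consequence.

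\begin{lem}\label{orbit}
Let $G$ act ergodically on $L^\infty(X)$. If $L^\infty(X)^K$ has a minimal projection for some compact subgroup $K$, then $G$ has a conull orbit in $X$.
\end{lem}

\begin{proof}
The group $K$ acts ergodically on a subset of positive measure. As $K$ is compact, the space $X/K$ is countably separated, so this subset is a single $K$-orbit up to a null set. The $G$-orbit containing it is conull by ergodicity.
\end{proof}

\begin{prop}\label{supp}
Let $G$ be totally disconnected. Every integrable ergodic action of $G$ has the form $\Ind_H^GM$, where $H$ is a closed subgroup acting integrably and ergodically on a factor $M$. The pair $(H,M)$ is unique up to conjugacy. If $H$ has a finitely generated open pro-$p$ subgroup, then $M$ is of type I.
\end{prop}

\begin{proof}
Let $G$ act on $N$, let $K\subset G$ be a compact open subgroup, and let $e$ be a minimal projection of $N^K$. Its central support $z$ in $N$ is $K$-invariant. If $z'\leq z$ is a $K$-invariant central projection, then $z'e$ is $e$ or $0$, so that $z'$ is $z$ or $0$. By Lemma \ref{orbit}, the center of $N$ is therefore $L^\infty(G/H)$ for a closed subgroup $H$. Together with Lemma \ref{ind} and the facts recalled before it, this proves the first two claims.

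Let now $L\subset H$ be a finitely generated open pro-$p$ subgroup and let $f$ be a minimal projection of $M^L$. Then $L$ acts ergodically on the factor $fMf$, which is finite dimensional by Proposition \ref{cpt}. Hence $M$ is of type I.
\end{proof}

\begin{dfn}
The subgroup $H$, defined up to conjugacy, is called the support of the action. The support of a dual cocycle $\Omega$ is that of $N_\Omega$.
\end{dfn}

\begin{thm}\label{erg}
For a group $G$ with an open pro-$p$ subgroup, the following are equivalent:
\begin{enumerate}
\item every closed pro-$p$ subgroup of $G$ is finitely generated;
\item every integrable ergodic action of $G$ has the form $\Ind_H^G(\CB(\CH),\Ad\pi)$, where $\pi$ is a square integrable irreducible projective representation of a closed subgroup $H$;
\item every von Neumann algebra with an integrable ergodic action of $G$ is of type I.
\end{enumerate}
These properties hold for all $p$-adic Lie groups. The pair $(H,\pi)$ in (2) is unique up to conjugacy and projective equivalence, and every such pair occurs.
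\end{thm}

\begin{proof}
An action on $\CB(\CH)$ has the form $\Ad\pi$. It is ergodic and integrable if and only if $\pi$ is irreducible and square integrable \cite[Remark 2.2]{BGNT1}. Hence Proposition \ref{supp} and Lemma \ref{ind} give $(1)\Rightarrow(2)$ and the last assertion. The implication $(2)\Rightarrow(3)$ is clear.

If a closed pro-$p$ subgroup $C$ is not finitely generated, then $C/\Phi(C)\simeq\prod_{\mathbb N}(\Z/p\Z)^2$. Each factor acts ergodically on $M_p(\C)$ by the finite Weyl system, so $C$ acts ergodically on the II$_1$ factor $R=\bigotimes_{\mathbb N}M_p(\C)$. Then $\Ind_C^GR$ is not of type I. This proves $(3)\Rightarrow(1)$.
\end{proof}

\begin{rmk}\label{charp}{\rm
If $\k$ has characteristic $p$, its ring of integers $\CO_\k$ is isomorphic to $\prod_{\mathbb N}(\Z/p\Z)^2$, and $R$ is a twisted group von Neumann algebra of $\widehat{\CO}_\k$. Every group containing a closed copy of $\CO_\k$ thus has a dual cocycle for which $N_\Omega$ is of type II.}
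\end{rmk}

\section{A Movshev type Theorem}\label{MT}

By Theorem \ref{erg}, each Galois object of a $p$-adic Lie group comes from a pair of central type. It remains to show that each such pair admits a quantization map \eqref{Op}. This is known when $\omega$ is trivial \cite[Theorem 2.13]{BGNT1}, and the projective case is left as a question there. In the next two subsections, $H$ is a $p$-adic Lie group, $(H,\omega)$ is of central type, and we keep the notation of Subsection \ref{RT}.

\subsection{The unimodular groups of central type}

Given a lifted subgroup $K$, we say that $g\in\tilde H$ is \emph{$K$-regular} if $gKg^{-1}\cap\T K\subset K$. In the representation $\lambda^\omega$, the compression of $g$ to the $K$-fixed vectors is the convolution by a function supported on $\T KgK$. This function is non-zero exactly when $g$ is $K$-regular. Now $\lambda^\omega$ is a multiple of $\pi$. Hence $P_K\pi(g)P_K$ vanishes if $g$ is not regular, and regular elements of distinct double cosets give linearly independent operators. Consequently:
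\begin{equation}\label{reg}
\mbox{if $\dim\CH^K<\infty$, the $K$-regular elements form a compact set.}
\end{equation}

We need three facts about Willis' scale $s(g):=\min_O[O:O\cap g^{-1}Og]$, where $O$ runs over the compact open subgroups.
\begin{enumerate}
\item[(S1)] $s(g^n)=s(g)^n$ for $n\geq0$ \cite{Wi1,Wi2}.
\item[(S2)] In a $p$-adic Lie group, the minimum is attained at arbitrarily small subgroups \cite[Theorem 3.5]{Wa}, \cite[Theorem 3.32]{BW}.
\item[(S3)] A compactly generated $p$-adic Lie group in which each element normalizes a compact open subgroup has arbitrarily small compact open normal subgroups \cite{GW}.
\end{enumerate}

\begin{prop}\label{unimod}
The following properties are equivalent:
\begin{enumerate}
\item $H$ is unimodular;
\item $\dim\CH^K<\infty$ for every lifted subgroup $K$;
\item $H$ is an increasing union of compact open subgroups.
\end{enumerate}
\end{prop}

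\begin{proof}
$(3)\Rightarrow(1)$ is clear and $(1)\Rightarrow(2)$ follows from \eqref{HS}.

$(2)\Rightarrow(3)$ Fix a compact open subgroup $O_0\subset H$ with a homomorphic section $\kappa:O_0\to\tilde H$. Let $g\in H$, with a lift $\tilde g$. The two sides of the equation
\begin{equation}\label{comm}
\tilde g\,\kappa(k)\,\tilde g^{-1}=\kappa(gkg^{-1})
\end{equation}
differ by a character of $O_0\cap g^{-1}O_0g$. Hence \eqref{comm} holds for all $k$ in an open subgroup $O_g\subset O_0$. By (S2), choose $O\subset O_g$ realizing $s(g)$. By (S1) we have
$$
\Big[O:\bigcap_{j=0}^ng^{-j}Og^j\Big]\leq[O:O\cap g^{-1}Og]^n=s(g^n)\leq[O:O\cap g^{-n}Og^n].
$$
So if $k$ and $g^nkg^{-n}$ lie in $O$, then so does $g^jkg^{-j}$ for $0\leq j\leq n$. Iterating \eqref{comm}, we find that $\tilde g^n$ is $\kappa(O)$-regular for all $n\geq0$. By \eqref{reg}, $g$ lies in a compact subgroup, and therefore normalizes arbitrarily small compact open subgroups.

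Let now $L$ be the subgroup generated by $O_0$ and by finitely many elements $g_i$. By (S3), it has a compact open normal subgroup $O\subset\bigcap_iO_{g_i}$. By \eqref{comm}, $\kappa(O)$ is normal in $\tilde L$, so all the elements of $\tilde L$ are $\kappa(O)$-regular. By \eqref{reg}, $L$ is compact.
\end{proof}

\subsection{The quantization map}

\begin{prop}\label{quant}
The representation $\Pi:=\pi\otimes\bar\pi$ is unitarily equivalent to $\lambda$.
\end{prop}

\begin{proof}
Assume first that $H$ is unimodular, and fix a lifted subgroup $K$. By Proposition \ref{unimod} and \eqref{reg}, there is a compact open subgroup $L$ such that $\tilde L$ contains all the $K$-regular elements. By irreducibility, the operators $P_K\pi(g)P_K$ span $\CB(\CH^K)$. Hence $\pi(\tilde L)''$ contains a rank one projection, and some irreducible $\omega$-representation $\sigma$ of $L$ occurs in $\pi$ exactly once.

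For any irreducible $\omega$-representation $\tau$ of $L$, a minimal projection attached to $\tau$ in the twisted group algebra is a function $f$ with $\|f\|_2^2=\dim\tau/\Vol(L)$. By the Plancherel formula, $\tau$ has multiplicity $\dim\tau/(d\Vol(L))$ in $\pi$. Thus $\dim\sigma=d\Vol(L)$, and the sum of $\dim\sigma$ copies of $\pi|_L$ is $\lambda^\omega_L$. Since $\sigma\otimes\overline{\lambda^\omega_L}$ is the sum of $\dim\sigma$ copies of $\lambda_L$ and all multiplicities are finite, we get
$$
\sigma\otimes\bar\pi|_L\simeq\lambda_L.
$$
Next, $\Ind_L^H\sigma$ is contained in $\lambda^\omega$, so it is a multiple of $\pi$. An intertwiner from $\Ind_L^H\sigma$ to $\pi$ is determined by its restriction to $\sigma$, hence $\Ind_L^H\sigma\simeq\pi$. Therefore $\Pi\simeq\Ind_L^H(\sigma\otimes\bar\pi|_L)\simeq\lambda$.

Assume now that $H$ is not unimodular. A representation with properly infinite commutant is equivalent to its countable multiple. By \eqref{fell}, it thus suffices to prove that $\lambda$ and $\Pi$ have properly infinite commutants. The commutant of $\lambda$ is isomorphic to $W^*(H)$. A normal tracial state $t$ on it would give a conjugation invariant function $g\mapsto t(\lambda_g)$ in $C_0(H)$, equal to $1$ at the identity. Then $H$ would have an invariant compact neighborhood of the identity and would be unimodular.

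Suppose that the commutant of $\Pi$ has a non-zero finite central projection $z$. By \eqref{fell}, we may view $z$ as a central projection of $W^*(H)$, acting in each representation $\pi\otimes\bar\varrho$. By Proposition \ref{unimod}, some $\CH^K$ contains an infinite orthonormal sequence $(\eta_n)$. The functions $\langle\eta_n,\pi(g)\eta_n\rangle$ are $K$-bi-invariant. After passing to a subsequence, they therefore converge pointwise to a \emph{continuous} positive definite function. We write it as $\langle\eta,\varrho(g)\eta\rangle$, where $\varrho$ is an $\omega$-representation with cyclic unit vector $\eta$. The subspace $\CH\otimes\bar\eta$ is cyclic for $\pi\otimes\bar\varrho$, so there is $\xi\in{\rm Dom}(D^{1/2})$ with $z(\xi\otimes\bar\eta)\neq0$.

Define intertwiners with values in $L^2(H)$ by
$$
(T_nx)(g):=\big\langle\Pi(g)(\xi\otimes\bar\eta_n),x\big\rangle,\qquad(Ty)(g):=\big\langle(\pi\otimes\bar\varrho)(g)(\xi\otimes\bar\eta),y\big\rangle.
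$$
View $x$ as a Hilbert-Schmidt operator. Bessel's inequality and \eqref{orth} give
$$
\sum_n\|T_nx\|^2\leq\int_H\|x^*\pi(g)\xi\|^2\,dg=\|D^{1/2}\xi\|^2\,\|x\|_2^2.
$$
So the sequence $(T_n)$ is bounded and tends to zero strongly. The same estimate shows that $T$ is bounded. Testing on $C_c(H)$ and using dominated convergence, we get $T_nT_n^*\to TT^*$ weakly. Hence $T_nzT_n^*\to TzT^*$ weakly.

All these operators belong to the commutant of $z\Pi\oplus z\lambda$. In this algebra, the projection onto the first summand is finite and has central support $1$. So there is a faithful normal semifinite trace $t$ which is finite on this projection. By lower semicontinuity,
$$
t(TzT^*)\leq\liminf t(T_nzT_n^*)=\liminf t(zT_n^*T_nz)=0.
$$
Thus $Tz=0$. But the continuous function $Tz(\xi\otimes\bar\eta)$ takes the value $\|z(\xi\otimes\bar\eta)\|^2\neq0$ at the identity, a contradiction.
\end{proof}

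\begin{rmk}{\rm
In the unimodular case, the map $\Op$ just constructed satisfies an estimate of Calder\'on-Vaillancourt type, as the Fuchs calculus of \cite{GJ2} does. For an open subgroup $O\subset L$, the operator $\Op(1_O)$ has rank at most $\dim\sigma$, hence trace norm at most $(d\Vol(L)\Vol(O))^{1/2}$. For $F$ bounded and right $O$-invariant, \eqref{orth} then shows that
$\Op(F):=\Vol(O)^{-1}\int_HF(g)\,\pi(g)\Op(1_O)\pi(g)^*\,dg$
converges weakly, with
$$
\|\Op(F)\|\leq d^{-1/2}\,[L:O]^{1/2}\,\|F\|_\infty.
$$}
\end{rmk}

We can now prove our main result.

\begin{thm}\label{main}
Let $G$ be a $p$-adic Lie group. The maps $\Omega\mapsto N_\Omega$ and $(H,\omega)\mapsto\Ind_H^G(\CB(\CH),\Ad\pi)$ give bijections between:
\begin{enumerate}
\item the set $H^2(\hat G;\T)$ of classes of dual unitary $2$-cocycles on $G$;
\item the set of isomorphism classes of Galois objects of $G$;
\item the set of conjugacy classes of pairs $(H,\omega)$ of central type, with $H$ closed in $G$.
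\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{supp} and Lemma \ref{ind} (i), the Galois objects of $G$ correspond to the conjugacy classes of pairs $(H,M)$, where $M$ is a Galois object of $H$ and a factor, necessarily of type I. By (B), this is the bijection between (2) and (3). The map from (1) to (2) is injective by (A). It is surjective by Proposition \ref{quant}, (C) and Lemma \ref{ind} (ii).
\end{proof}

\subsection{The linear groups of central type}

We now describe the pairs of Theorem \ref{main} when $H$ is \emph{linear}, that is, closed in some $\GL_n(\Q_p)$. This covers the closed subgroups of linear algebraic groups over finite extensions of $\Q_p$.

For the first lemma, $H$ is any totally disconnected group and $\omega\in H^2(H;\T)$. Let $V$ be a closed normal subgroup such that $\tilde V$ is Abelian. The set $X$ of characters of $\tilde V$ which restrict to the identity of $\T$ is an affine space over $\hat V$, on which $H/V$ acts by affine maps. For $\chi\in X$ with stabilizer $H_\chi$, we let $\omega_\chi$ be the class of the central extension $\tilde H_\chi/\ker\chi$ of $H_\chi/V$. The sufficiency part below is Mackey's analysis \cite{Ma1}, as used in \cite{BGNT2,BGNT3}.

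\begin{lem}\label{mackey}
The pair $(H,\omega)$ is of central type if and only if $H$ has a conull orbit $H\chi$ in $X$ and $(H_\chi/V,\omega_\chi)$ is of central type.
\end{lem}

\begin{proof}
Let $(H,\omega)$ be of central type. Then $\pi(\tilde V)''\simeq L^\infty(X)$, and $H$ acts ergodically on this algebra since $\pi$ is irreducible. Fix a lifted subgroup $K$. The algebra $L^\infty(X)^K$ commutes with $P_K$. It also commutes with $D$, because $\Delta=1$ on the normal Abelian subgroup $V$. By \eqref{HS}, the restriction of $D$ to $\CH^K$ has a non-zero finite dimensional eigenspace. So $L^\infty(X)^K$ has a finite dimensional normal representation, hence a minimal projection. By Lemma \ref{orbit}, there is a conull orbit.

Assume now only that $H\chi$ is conull. Then $\lambda^\omega=\int_X^\oplus\Ind_{\tilde V}^{\tilde H}\chi'\,d\chi'$ is a multiple of $\Ind_{\tilde V}^{\tilde H}\chi$. By the imprimitivity theorem, the commutant of the latter is isomorphic to that of $\Ind_{\tilde V}^{\tilde H_\chi}\chi$, which is the regular $\omega_\chi$-representation of $H_\chi/V$. So one pair is of central type exactly when the other is.
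\end{proof}

A \emph{vector subgroup} of $\GL_n(\Q_p)$ is the exponential of a vector space of commuting nilpotent matrices.

\begin{lem}\label{base}
Let $(H,\omega)$ be of central type, with $H$ linear and infinite. Then $H$ contains a non-trivial normal vector subgroup.
\end{lem}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of $H$ and let $\mathbf U$ be its unipotent radical. Put $U=\mathbf U(\Q_p)$, and let $\mathfrak h,\mathfrak u$ be the Lie algebras of $H$ and $U$.

Suppose first that $H\cap U$ is not compact. Take $Y_j\to\infty$ in $\mathfrak u$ with $\exp Y_j\in H$, so that $\exp(\Z_pY_j)\subset H$. Rescaling the $Y_j$ to the unit sphere and passing to a limit, we find that
$$
\Sigma:=\{Y\in\mathfrak u\;:\;\exp(\Q_pY)\subset H\}\neq\{0\}.
$$
The set $\Sigma$ is $\Ad(H)$-invariant. Let $\mathfrak v$ be the last non-zero term of the lower central series of the Lie algebra generated by $\Sigma$. It is Abelian and $\Ad(H)$-invariant. It is additively generated by the iterated brackets of maximal length of elements of $\Sigma$. The exponential of such a bracket is the corresponding iterated group commutator, so it lies in $H$. Hence $\exp\mathfrak v$ is the required subgroup.

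Suppose now that $H\cap U$ is compact. We show that $H$ is finite. For $g\in H$, the determinant of $\Ad g$ on $\mathfrak h\cap\mathfrak u$ has modulus one, since $g$ normalizes the compact group $H\cap U$. The space $\mathfrak h/(\mathfrak h\cap\mathfrak u)$ is an invariant subspace of the Lie algebra of the reductive group $\mathbf G/\mathbf U$. The determinant on this subspace is trivial on the identity component of $\mathbf G/\mathbf U$, which is generated by its center and its derived group, so it has finite order. Hence $H$ is unimodular. By Proposition \ref{unimod}, it is an increasing union of compact open subgroups $L_j$.

Let $\theta$ be a rational representation of $\mathbf G$ with kernel $\mathbf U$. It is semisimple, so $\theta(H)$ spans a semisimple algebra, on which the trace form is non-degenerate. Since each element of $H$ lies in a compact subgroup, we have $|\Tr\theta(gh)|_p\leq1$ for all $g,h\in H$. Therefore $\theta(H)$ is bounded and its closure $C$ is a compact $p$-adic Lie group. Let $C_0\subset C$ be an open pro-$p$ subgroup. For $j$ large, $\theta(L_j)\cap C_0$ maps onto the finite group $C_0/\Phi(C_0)$, so it equals $C_0$. Hence $\theta(L_j)=C$ for some $j$, and $H=L_j(H\cap U)$ is compact. Then $\pi$ is finite dimensional, hence so is $W^*(H;\omega)$, and $H$ is finite.
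\end{proof}

Let $H$ be linear, let $\omega\in H^2(H;\T)$ and let $V\neq1$ be a normal vector subgroup of $H$. With $\Psi$ a fixed non-trivial character of $\Q_p$, the commutator of $\tilde V$ is $\Psi\circ B$ for an $H$-invariant alternating bilinear form $B$ on $V$. If $B$ is non-degenerate, $V$ has a unique irreducible $\omega$-representation $\tau$. By \cite{Ma1}, $\tau$ extends to a projective representation $\tau'$ of $H$, and
\begin{equation}\label{obs}
\Ind_{\tilde V}^{\tilde H}\tau\simeq\tau'\otimes\lambda^{\omega'}_{H/V}
\end{equation}
for a class $\omega'\in H^2(H/V;\T)$, the Mackey obstruction.

\begin{dfn}
A reduction of $(H,\omega)$ is either the pair $(H/V,\omega')$, when $B$ is non-degenerate, or the pair $(H_\chi/V,\omega_\chi)$, when $B=0$ and $H\chi$ is conull in $X$.
\end{dfn}

The reduced group is again linear. Indeed, the Zariski closure $\mathbf V$ of $V$ is normal in the Zariski closure $\mathbf G$ of $H$, and $\mathbf G(\Q_p)/V=(\mathbf G/\mathbf V)(\Q_p)$.

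\begin{thm}\label{red}
Let $H$ be linear. Then $(H,\omega)$ is of central type if and only if a finite sequence of reductions leads from it to a finite group of central type. In that case, $\dim H$ is even.
\end{thm}

\begin{proof}
A pair is of central type if and only if any given reduction of it is. For $B=0$ this is Lemma \ref{mackey}. For $B$ non-degenerate, $\lambda^\omega$ is a multiple of \eqref{obs}, whose commutant is that of $\lambda_{H/V}^{\omega'}$ because $\tau$ is irreducible.

Let $(H,\omega)$ be of central type and infinite. By Lemma \ref{base}, we may choose a minimal non-trivial normal vector subgroup $V$. The radical of $B$ is invariant, so $B$ is non-degenerate or zero. In the second case Lemma \ref{mackey} provides a conull orbit. Hence a reduction exists. In the first case it lowers the dimension by $\dim V$, which is even. In the second case it lowers it by $2\dim V$, since an orbit of dimension less than $\dim V$ is a null set. We conclude by induction on the dimension.
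\end{proof}

\begin{cor}
(i) Let $\mathbf G$ be a connected reductive group over a finite extension $\k$ of $\Q_p$. The support of a dual cocycle on $\mathbf G(\k)$ is finite or lies in a proper parabolic $\k$-subgroup.

(ii) Every dual cocycle on $\SL_2(\Q_p)$ is cohomologous to $1$.
\end{cor}

\begin{proof}
(i) By Lemma \ref{base}, an infinite support normalizes a non-trivial unipotent $\k$-subgroup. The normalizer of such a subgroup lies in a proper parabolic $\k$-subgroup \cite{BT}.

(ii) The Sylow subgroups of a finite subgroup of $\SL_2(\Q_p)$ are cyclic or generalized quaternion, so its Schur multiplier is trivial. Hence a finite support is trivial. An infinite support $H$ contains and normalizes, after conjugation, the upper unitriangular group $V\simeq\Q_p$, and $B=0$. The Abelian group $H/V\subset\Q_p^\times$ acts on the affine line $X$, the element $a$ having linear part $a^{-2}$. If $H/V$ is infinite, it fixes a point, and each other orbit lies in a single coset of the squares. If it is finite, so are its orbits. In both cases there is no conull orbit, which contradicts Lemma \ref{mackey}. By Theorem \ref{main}, there is only one class.
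\end{proof}

\section{The affine group of a local field}\label{AG}

In this section, $\k$ is a non-Archimedean local field of arbitrary characteristic. In view of Remark \ref{charp}, Theorem \ref{erg} is not available. We replace it by Abelian duality, in the form of Landstad's theorem \cite{La}: if an Abelian group $A$ acts on $B$, and if $w$ is a unitary representation of $\hat A$ in $B$ such that $w_\chi$ is an eigenvector of weight $\bar\chi$ for each $\chi$, then $B$ is the crossed product of $B^A$ by $\Ad w$. The matched pair $(Q,S)$ found below is of the kind which appears in the bicrossed products of \cite{BGNT1}. Here it is extracted from an arbitrary Galois object.

\subsection{The supports}

\begin{prop}\label{affsupp}
Let $H\subset\Aff(\k)$ be a closed subgroup which is not contained in the translation group $\k$. Assume that $H$ has a Galois object $N$ which is a factor. Then $N$ is of type I, and $H$ is conjugate to $\Aff(F)$ for a closed non-discrete subfield $F\subset\k$.
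\end{prop}

\begin{proof}
Put $V:=H\cap\k$ and $Q:=H/V\neq1$. The group $Q$ injects continuously into $\k^\times$ and acts on $V$ by multiplication. Write $N\rtimes H=\CB(\mathcal K)$ and let $\CP\simeq N\rtimes V$ be the subalgebra generated by $N$ and $\lambda_V$.

\smallskip
\emph{Step 1: $\CP$ is of type I, and its center $Z$ is $Q$-equivariantly isomorphic to $L^\infty(Q)$.}
The group $\hat Q$ acts on $\CB(\mathcal K)$ by the dual automorphisms, which fix $N$ and send $\lambda_h$ to $\chi(h)\lambda_h$. This action is implemented by a projective representation, whose commutator is a continuous alternating bicharacter of $\hat Q$.

We have $\k^\times\simeq\Z\times\mu\times\Z_p^I$, with $\mu$ finite cyclic and $I$ at most countable. So the characters of finite order of $\k^\times$ form the product of a divisible torsion group by a finite cyclic group. Every alternating bicharacter of such a group is trivial. These characters separate the points of $Q$, so their restrictions are dense in $\hat Q$. Hence the commutator is trivial, and the dual action is implemented by a unitary representation $w$ of $\hat Q$.

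The group $Q$ acts ergodically on the commutant $\CP'$ by $\Ad\lambda_h$, and $w_\chi\in\CP'$ has weight $\bar\chi$. By Landstad's theorem, $\CP'=w(\hat Q)''\simeq L^\infty(Q)$. This algebra is commutative, which proves the claim.

\smallskip
\emph{Step 2: a matched pair.}
Let $\beta$ be the dual action of $\hat V$ on $\CP$, so that $\CP^\beta=N$. It is ergodic on $Z$ because $N$ is a factor. Let $\Lambda\subset\hat V$ be the kernel of the action on $Z$. It is $Q$-invariant, and $E:=\hat V/\Lambda$ is the dual of a closed $Q$-invariant subgroup $V_0\subset V$. Since $Z\neq\C$, we have $V_0\neq0$.

The actions $\beta$ and $\Ad\lambda$ combine into an action of $\Gamma:=E\rtimes Q$ on $Z$. By Step 1, in a point realization the subgroup $Q$ has a free conull orbit. If $S\subset\Gamma$ is the stabilizer of a point of this orbit, then $Z=L^\infty(\Gamma/S)$, $Q\cap S=1$ and $QS$ is conull in $\Gamma$. Then $SQ$ is conull too. In other words, \emph{the affine action of $S$ on $\Gamma/Q=E$ has a free conull orbit.}

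Since $E$ is ergodic on $\Gamma/S$, the subgroup $ES$ is dense in $\Gamma$. So the closed subgroup $S\cap E$, which is normalized by $ES$, is normal in $\Gamma$. It thus acts trivially on $Z$, whence $S\cap E=1$. Therefore $S$ is Abelian and injects into $Q$ with dense image.

Let $s\in S$ have image $a\neq1$. Multiplication by $a-1$ is a topological embedding of $V_0$ into itself, so its transpose is surjective. Hence $s$ has fixed points in $E$. They form a coset of the dual of $V_0/(a-1)V_0$, and this coset is $S$-invariant.

\smallskip
\emph{Step 3: $Q$ is not contained in $\CO_\k^\times$.}
If $Q$ is finite, then Step 2 gives $|V_0|=|E|=|S|=|Q|$. But $Q$ acts freely on $V_0\setminus\{0\}$, so $|Q|$ divides $|Q|-1$, which is absurd.

If $Q\subset\CO_\k^\times$ is infinite, we can choose $s$ such that $t:=a-1$ satisfies $0<|t|_\k<1$. Let $A$ be $\Z_p$ in characteristic zero and $\F_p[[t]]$ in characteristic $p$. Then $\k$ is finite dimensional over the fraction field $A'$ of $A$, and the closed $A$-submodule $V_0$ is isomorphic to $A'^{\,r}\times A^m$. Its submodule $tV_0$ has the same invariants $r$ and $m$, hence finite index. By Step 2, $S$ has a finite orbit in $E$. The linear parts of the elements of $S$ lie in a compact group, namely the closure of $Q$ in $\CO_\k^\times$. So all the $S$-orbits are relatively compact. One of them is dense, hence $E$ is compact and $V_0$ is discrete. As $t^nv\to0$ for $v\in V_0$, this forces $V_0=0$, a contradiction.

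\smallskip
\emph{Step 4: the subfield.}
By Step 3 and density, we can choose $s\in S$ with $|a|_\k<1$. Let $F$ be the closed subring of $\k$ generated by $Q$. In characteristic $p$ it contains $\F_p((a))$. In characteristic zero it contains $\Q_p$, because $a^m\in p\Z_p[a]$ for large $m$. So $F$ is a finite dimensional algebra without zero divisors over a local field, hence a field. The groups $V_0$, $V$, $E$ and $\Lambda$ are vector spaces over $F$.

Now $(a-1)V_0=V_0$, so $S$ fixes a point of $E$. After conjugation by an element of $E$, the group $S$ is a closed dense subgroup of $Q$, that is $S=Q$. In particular $Z\simeq L^\infty(E)$, with $E$ acting by translations. Moreover $Q\subset F^\times$ has a conull orbit in $E\neq0$. Hence $\dim_FV_0=1$ and $Q=F^\times$.

\smallskip
\emph{Step 5: $\Lambda=0$.}
For $\xi\in\Lambda$, the automorphism $\beta_\xi$ fixes the center of the type I algebra $\CP$. So $\beta_\xi=\Ad u_\xi$ for a unitary $u_\xi\in\CP$, unique up to a unitary of $Z$. For $\zeta\in\hat V$, the unitary $\beta_\zeta(u_\xi)$ also implements $\beta_\xi$, hence
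$$
c(\zeta,\xi):=\beta_\zeta(u_\xi)u_\xi^*\in Z.
$$
This is a continuous $1$-cocycle in the variable $\zeta$. For $\zeta\in\Lambda$, it is the commutator of $u_\zeta$ and $u_\xi$, which does not depend on the choices. It is therefore $\beta$-invariant, hence a scalar, and it satisfies $c(b\zeta,b\xi)=c(\zeta,\xi)$ for $b\in F^\times$. The restriction of $c$ to $\Lambda\times\Lambda$ is an alternating bicharacter, which is separately and hence jointly continuous. Letting $b\to0$, we find that $c=1$ on $\Lambda\times\Lambda$.

So $c(\cdot,\xi)$ descends to a $1$-cocycle of $E$ with values in the unitary group of $Z=L^\infty(E)$. For the translation action, every such cocycle is a coboundary. We may therefore choose $u_\xi\in\CP^\beta=N$. Since $\beta_\xi$ fixes the factor $N$ pointwise, $u_\xi$ is a scalar. Thus $\beta_\xi={\rm id}$ and $\xi=0$.

\smallskip
\emph{Step 6: conclusion.}
We now have $V=V_0$ and $Z\simeq L^\infty(\hat V)$, equivariantly for $\beta$. Landstad's theorem gives $\CP\simeq N\bar\otimes Z$, so $N$ is of type I. After conjugation by a dilation, $V=F$. After a further conjugation by a translation, $H$ contains a dilation $x\mapsto ax$ with $a\neq1$. Its commutator with an element $x\mapsto a'x+b$ of $H$ is the translation by $(a-1)b$, so $b\in F$. Hence $H=\Aff(F)$.
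\end{proof}

\subsection{The list of dual cocycles}

The next lemma is essentially contained in \cite{GM}, where explicit formulas for the dual cocycles are given.

\begin{lem}\label{affct}
Let $F$ be a non-Archimedean local field. Inflation is an isomorphism $H^2(F^\times;\T)\simeq H^2(\Aff(F);\T)$. For each class $\omega$, the pair $(\Aff(F),\omega)$ is of central type and $\pi\otimes\bar\pi\simeq\lambda$.
\end{lem}

\begin{proof}
Let $H=\Aff(F)$ and $V=F$. The commutator of $\tilde V$ is continuous and invariant under dilations, hence trivial. The Abelian group $F^\times$ acts on the affine line $X$ with linear parts $a^{-1}$, so it has a unique fixed point $\chi_0$. Then $\ker\chi_0$ is normal in $\tilde H$, and $\tilde H$ is the pull-back of the extension $\tilde H/\ker\chi_0$ of $F^\times$. So inflation is surjective. It is injective because $H\to F^\times$ splits.

The orbit $X\setminus\{\chi_0\}$ is conull with stabilizer $V$. By Lemma \ref{mackey} and its proof, $(H,\omega)$ is of central type and $\pi$ is induced from a point of this orbit. Hence the restriction of $\pi$ to $\ker\chi_0\simeq F$ is the regular representation of $F$. This applies in particular to the representation $\pi_0$ attached to the trivial class. By \eqref{fell}, both $\pi\otimes\bar\pi$ and $\lambda$ are multiples of $\pi_0$. Both restrict to $F$ with infinite multiplicity, so they are infinite multiples of $\pi_0$.
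\end{proof}

\begin{thm}\label{aff}
Let $\k$ be a non-Archimedean local field. Every Galois object of $\Aff(\k)$ comes from a dual cocycle, and the dual cocycles of the subgroups $\k$ and $\Aff(F)$ give a bijection
$$
H^2\big(\widehat{\Aff(\k)};\T\big)\;\simeq\;H^2(\hat\k;\T)/\k^\times\;\sqcup\;\bigsqcup_{F}H^2(F^\times;\T),
$$
where $F$ runs over the closed non-discrete subfields of $\k$.
\end{thm}

\begin{proof}
By Proposition \ref{supp} and Lemma \ref{ind}, the Galois objects correspond to the conjugacy classes of pairs $(H,M)$, where $M$ is a Galois object of $H$ and a factor.

The pairs with $H\subset\k$ correspond in the same way to the Galois objects of $\k$, that is, by (A) and (D), to $H^2(\hat\k;\T)$. On these pairs, $\Aff(\k)$ acts through $\k^\times$.

For the other pairs, Proposition \ref{affsupp} allows us to assume that $H=\Aff(F)$, and $M$ is of type I. The field $F$ is determined by the image of $H$ in $\k^\times$. The group $\Aff(F)$ is its own normalizer. Indeed, if $x\mapsto ax+b$ normalizes it, then conjugating translations gives $a\in F$ and conjugating dilations gives $b\in F$. By (B) and Lemma \ref{affct}, the objects with support $\Aff(F)$ are thus parametrized by $H^2(F^\times;\T)$.

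All these objects come from dual cocycles, by (C), (D) and Lemmas \ref{affct} and \ref{ind} (ii). We conclude with (A).
\end{proof}

\begin{rmk}{\rm
(i) For $\k=\Q_p$ with $p$ odd, the first term is reduced to the trivial class and $F=\Q_p$. The non-trivial twists of $\Aff(\Q_p)$ are then parametrized by $H^2(\Q_p^\times;\T)$, which is the character group of $\Z_p^\times$.

(ii) The covariance group $G_n=U_n\ltimes\k$ of \cite{GJ2} contains no conjugate of a group $\Aff(F)$. By Proposition \ref{affsupp}, all its dual cocycles are cohomologous to dual cocycles of the translation group $\k$. In particular, the twists with non-Abelian support that one looks for in this setting cannot exist on $G_n$ itself, which explains the passage to the quotient $X_n$ in \cite{GJ2,Jo}.}
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BW} U. Baumgartner and G. Willis, \emph{Contraction groups and scales of automorphisms of totally disconnected locally compact groups}, Israel J. Math. 142 (2004), 221--248.

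\bibitem{BG} P. Bieliavsky and V. Gayral, \emph{Deformation quantization for actions of K\"ahlerian Lie groups}, Mem. Amer. Math. Soc. 236 (2015).

\bibitem{BGNT1} P. Bieliavsky, V. Gayral, S. Neshveyev and L. Tuset, \emph{Quantization of subgroups of the affine group}, J. Funct. Anal. 280 (2021); arXiv:1906.01889.

\bibitem{BGNT2} P. Bieliavsky, V. Gayral, S. Neshveyev and L. Tuset, \emph{Quantization of locally compact groups associated with essentially bijective $1$-cocycles}, arXiv:2312.00523.

\bibitem{BGNT3} P. Bieliavsky, V. Gayral, S. Neshveyev and L. Tuset, \emph{Kohn--Nirenberg quantization of the affine group and related examples}, arXiv:2604.08274.

\bibitem{BGNT4} P. Bieliavsky, V. Gayral, S. Neshveyev and L. Tuset, \emph{Facets of nondegeneracy: central type factor groups, Heisenberg representations and Hadamard matrices}, arXiv:2610.11785.

\bibitem{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971), 95--104.

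\bibitem{Da} A. Davydov, \emph{Galois algebras and monoidal functors between categories of representations of finite groups}, J. Algebra 244 (2001), 273--301.

\bibitem{DC} K. De Commer, \emph{Galois objects and cocycle twisting for locally compact quantum groups}, J. Operator Theory 66 (2011), 59--106.

\bibitem{DS} D. De Schreye, \emph{Integrable, ergodic actions of Abelian groups on von Neumann algebras}, Math. Scand. 53 (1983), 265--280.

\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd edition, Cambridge University Press, 1999.

\bibitem{DM} M. Duflo and C. Moore, \emph{On the regular representation of a nonunimodular locally compact group}, J. Funct. Anal. 21 (1976), 209--243.

\bibitem{EG} P. Etingof and S. Gelaki, \emph{The classification of triangular semisimple and cosemisimple Hopf algebras over an algebraically closed field}, Int. Math. Res. Not. (2000), 223--234.

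\bibitem{GJ1} V. Gayral and D. Jondreville, \emph{Deformation quantization for actions of $\Q_p^d$}, J. Funct. Anal. 268 (2015), 3357--3403.

\bibitem{GJ2} V. Gayral and D. Jondreville, \emph{Quantization of the affine group of a local field}, arXiv preprint, February 2017.

\bibitem{GM} V. Gayral and V. Marie, \emph{From projective representations to pentagonal cohomology via quantization}, arXiv:2305.03389.

\bibitem{Ge} S. Gelaki, \emph{Hopf $2$-cocycles for certain affine algebraic reductive groups}, arXiv:2607.18599.

\bibitem{GW} H. Gl\"ockner and G. Willis, \emph{Uniscalar $p$-adic Lie groups}, Forum Math. 13 (2001), 413--421.

\bibitem{HLS} R. H\o egh-Krohn, M. Landstad and E. St\o rmer, \emph{Compact ergodic groups of automorphisms}, Ann. of Math. 114 (1981), 75--86.

\bibitem{Jo} D. Jondreville, \emph{A locally compact quantum group arising from quantization of the affine group of a local field}, arXiv:1806.06565.

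\bibitem{La} M. Landstad, \emph{Duality theory for covariant systems}, Trans. Amer. Math. Soc. 248 (1979), 223--267.

\bibitem{Ma1} G. Mackey, \emph{Unitary representations of group extensions I}, Acta Math. 99 (1958), 265--311.

\bibitem{Ma2} G. Mackey, \emph{Point realizations of transformation groups}, Illinois J. Math. 6 (1962), 327--335.

\bibitem{MR} A. Medina and P. Revoy, \emph{Groupes de Lie \`a structure symplectique invariante}, Math. Sci. Res. Inst. Publ. 20, Springer, 1991, 247--266.

\bibitem{Mo} M. Movshev, \emph{Twisting in group algebras of finite groups}, Funct. Anal. Appl. 27 (1993), 240--244.

\bibitem{NT1} S. Neshveyev and L. Tuset, \emph{On second cohomology of duals of compact groups}, arXiv:1011.4569.

\bibitem{NT2} S. Neshveyev and L. Tuset, \emph{Deformation of $C^*$-algebras by cocycles on locally compact quantum groups}, Adv. Math. 254 (2014), 454--496.

\bibitem{Ri} M. Rieffel, \emph{Deformation quantization for actions of $\R^d$}, Mem. Amer. Math. Soc. 106 (1993).

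\bibitem{Ta} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem{Wa} J. S. P. Wang, \emph{The Mautner phenomenon for $p$-adic Lie groups}, Math. Z. 185 (1984), 403--412.

\bibitem{Was} A. Wassermann, \emph{Ergodic actions of compact groups on operator algebras II}, Canad. J. Math. 40 (1988), 1482--1527.

\bibitem{Wi1} G. Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. 300 (1994), 341--363.

\bibitem{Wi2} G. Willis, \emph{Further properties of the scale function on a totally disconnected group}, J. Algebra 237 (2001), 142--164.

\end{thebibliography}

\end{document}
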